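# Almost sharp wave kinetic theory of internal waves in an ideal rotating stratified fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional Boussinesq equations for an ideal rotating stratified fluid on a torus of size $L$, with Gaussian internal-wave data of amplitude $\varepsilon\ge L^{-1/2}$. With overwhelming probability the solution stays smooth for $t\le T_{\rm kin}(\log L)^{-C}$, where $T_{\rm kin}=\varepsilon^{-2}$. On this interval, the leading change of its energy spectrum is given by the three-wave kinetic equation of oceanic internal waves. We use no viscosity, forcing or frequency truncation, and we keep the vortical mode.

**Contents.** 1. Introduction. 2. The perturbation expansion. 3. Diagram counting and convergence results. Appendix A. Lattice points near the resonant set.

## 1. Introduction

The subject of this paper is the wave turbulence of the system
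$$
\partial_tu+u\cdot\nabla u+f\,e_3\times u+\nabla p=Nb\,e_3,\qquad \partial_tb+u\cdot\nabla b+Nu_3=0,\qquad \operatorname{div}u=0 \tag{B}
$$
in three dimensions. Here $u$ is the velocity, $b$ the normalized buoyancy, $f$ the Coriolis parameter and $N$ the buoyancy frequency. We assume $N>2f>0$, the usual ordering in the ocean. For $N<2f$ there are no resonant triads of waves.

### 1.1. Wave turbulence of internal waves

Internal waves carry energy from the scales at which winds and tides supply it to the scales at which it mixes the ocean. Since the work of Hasselmann [Has66], this transfer has been modelled by a kinetic equation, which we now recall.

Put $U=(u,b)$ and $JU=(fe_3\times u-Nbe_3,\,Nu_3)$, and let $P$ be the Leray projection acting on $u$. Then (B) reads
$$
\partial_tU+i\Lambda U+P(u\cdot\nabla U)=0,\qquad i\Lambda=PJP .
$$
On the space $\{k\cdot u=0\}$, the Hermitian matrix $\Lambda(k)$ has eigenvalues $0$ and $\pm\omega(k)$, where
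$$
\omega(k)=|k|^{-1}\sqrt{N^2|k_h|^2+f^2k_3^2}\in[f,N]
$$
and $k_h$ is the horizontal part of $k$.

A *mode* is a pair $\alpha=(k_\alpha,\iota_\alpha)$ with $k_\alpha\neq0$ and $\iota_\alpha\in\{+,-,0\}$. Its frequency is $\lambda_\alpha=\iota_\alpha\omega(k_\alpha)$. It is a *wave* if $\iota_\alpha\ne0$, and *vortical* otherwise. Set $\bar\alpha=(-k_\alpha,-\iota_\alpha)$ and choose unit eigenvectors $E_\alpha=(u_\alpha,b_\alpha)$ with $E_{\bar\alpha}=\overline{E_\alpha}$. The pressure $p_\alpha$ and displacement $\xi_\alpha$ of a wave are defined by
$$
-i\lambda_\alpha E_\alpha+JE_\alpha+ip_\alpha(k_\alpha,0)=0,\qquad \xi_\alpha=iu_\alpha/\lambda_\alpha. \tag{1.1}
$$
The dot product is always bilinear. For three waves with $k_1+k_2+k_3=0$, define the symmetric coefficient
$$
\Gamma_{123}=\sum_{j\in\mathbb Z/3}p_j\,(k_j\cdot\xi_{j+1})(k_j\cdot\xi_{j+2}).
$$

Given an energy spectrum $\phi$, write $\phi_\alpha=\phi(\iota_\alpha k_\alpha)$ for a wave $\alpha$. The kinetic equation is $\partial_\tau\phi=\mathcal K(\phi)$, where
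$$
\mathcal K(\phi)(k)=\pi\sum_{\iota_\beta,\iota_\gamma=\pm}\int|\Gamma_{\bar\alpha\beta\gamma}|^2\,\lambda_\alpha\big(\lambda_\alpha\phi_\beta\phi_\gamma-\lambda_\beta\phi_\alpha\phi_\gamma-\lambda_\gamma\phi_\alpha\phi_\beta\big)\,\delta(\Omega)\,dk_\beta. \tag{WKE}
$$
Here $\alpha=(k,+)$, $k_\gamma=k-k_\beta$ and $\Omega=\lambda_\beta+\lambda_\gamma-\lambda_\alpha$. The measure $\delta(\Omega)dk_\beta$ is $dS/|\nabla\Omega|$ on the regular part of $\{\Omega=0\}$. It is locally finite by Lemma A.1.

### 1.2. The setup

We work on $(\mathbb R/2\pi L\mathbb Z)^3$ with fields of mean zero, and write
$$
U(x)=L^{-3/2}\sum_{k\in\mathcal Z}\hat U(k)e^{ik\cdot x},\qquad \mathcal Z=L^{-1}\mathbb Z^3\setminus\{0\},\qquad A_\alpha=\overline{E_\alpha}\cdot\hat U(k_\alpha).
$$
Fix a nonnegative $\phi\in C_c^\infty(\mathbb R^3)$, supported in the ball $B_R$ with $R\ge1$. Let $g_k$ be independent standard complex Gaussians. The initial datum is
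$$
U_{\rm in}=\varepsilon L^{-3/2}\sum_{k\in\mathcal Z}\sqrt{\phi(k)}\,\big(g_kE_{(k,+)}e^{ik\cdot x}+\text{c.c.}\big). \tag{1.2}
$$
Its typical pointwise size is $\varepsilon$, and its total energy is of order $\varepsilon^2L^3$.

### 1.3. Statement of the results

**Theorem 1.1.** *There are constants $C_0,C,c>0$, depending only on $f,N,\phi$, with the following property. Let $L$ be large, let $L^{-1/2}\le\varepsilon\le(\log L)^{-C_0}$, and set*
$$
T_{\rm kin}=\varepsilon^{-2},\qquad T=T_{\rm kin}(\log L)^{-C_0}.
$$
*Then there is an event $\mathcal G$ of probability at least $1-e^{-(\log L)^2}$ such that the following hold.*

1. *On $\mathcal G$, the solution of* (B) *with datum* (1.2) *is smooth on $[0,T]$. On this interval it satisfies $\|U(t)\|_{W^{1,\infty}}\le\varepsilon(\log L)^C$, and its vortical part is bounded pointwise by $\varepsilon^2(\log L)^C$.*
2. *For all $1\le t\le T$ and all $k\in\mathcal Z$,*
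$$
\Big|\varepsilon^{-2}\,\mathbb E\big(\mathbf 1_{\mathcal G}|A_{(k,+)}(t)|^2\big)-\phi(k)-\frac t{T_{\rm kin}}\mathcal K(\phi)(k)\Big|\le C\frac t{T_{\rm kin}}\Big(t^{-c}+\frac1{\log L}\Big).
$$

**Remark 1.2.** The standard energy method gives existence for times at most of order $\varepsilon^{-1}$. Part (1) reaches $\varepsilon^{-2}$ up to logarithms, although the system is quasilinear and has three-wave resonances.

**Remark 1.3.** The theorem stops a power of $\log L$ short of $T_{\rm kin}$, and it identifies the first order in $t/T_{\rm kin}$. We make no claim for $t\sim T_{\rm kin}$. The gap $\omega\ge f>0$ is used throughout, so the case without rotation is not covered.

### 1.4. Ideas of the proof

**1.4.1. Tree terms.** We expand the solution in powers of the datum. Moments of the terms are sums over cubic Feynman graphs. As in [DH21] and [Ma22], we cut each graph into single vertices and count lattice points at each one. The vertices are ordered by an $st$-numbering [LEC67], and each is measured in a tensor norm of the kind used in [DNY22]. Time integrals are treated by Young's method [You36] at the critical exponent $1/2$. Each vertex then loses only a power of $\log L$.

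**1.4.2. The vortical mode.** Two waves of equal frequency are resonant with a vortical mode, and the counting estimate for such triads is too weak. Their coupling is known to vanish at resonance [LR91]. We exploit this to all orders by using Ertel's potential vorticity as an unknown.

**1.4.3. The loss of derivatives.** Diagrams control about $(\log L)^2$ terms of the series. This is far too few, since the energy estimate loses a factor of about $e^{\varepsilon T}$. We therefore bound almost $\varepsilon^{-1}$ terms by a second argument.

The term of order $n$ has frequencies $O(n)$, so a derivative costs a factor $n$. A normal form removes the transport by the waves, and a random matrix bound controls the remaining terms of size $\varepsilon$. The resulting growth $e^{cn}$, with $c$ small, is absorbed by shrinking the radius of convergence in the amplitude, as in the Cauchy–Kovalevskaya theorem [Nir72]. The long partial sum is accurate enough for the energy estimate to finish the proof.

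**1.4.4. The main term.** Eulerian amplitudes are not canonical variables. Nonresonant triads therefore give individual contributions as large as the collision term. We show that these cancel, using the self-adjoint equation for the Lagrangian displacement [FR60].

### 1.5. Notations

We set
$$
\ell=\log L,\qquad n_0=\lceil\ell^2\rceil,\qquad K_0=Rn_0,\qquad n_*=\lfloor\varepsilon^{-1}\ell^{-C_1}\rfloor.
$$
Constants denoted by $C$, and those implicit in $\lesssim$, depend only on $f,N,\phi$. We write $X\lessapprox Y$ for $X\le\ell^CY$. We choose $C_1$ large compared with these constants, then $C_0$ large compared with $C_1$, and then $L$ large. In particular $\ell^3\le n_*\le L^{1/2}$ and $1\le T\le L$.

The norm $\|U\|_2$ is the $\ell^2$ norm of $\hat U$, and $U_u$ is the velocity part of $U$. The projections onto the wave and vortical modes are $\Pi$ and $\Pi_0$. The *displacement* $\Xi U$ is $(i\Lambda^{-1}\Pi U)_u$. Since $\omega\ge f$, the symbols of $\Lambda,\Pi,\Pi_0,\Xi$ are smooth away from the origin and homogeneous of degree zero.

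For any such symbol $M$, and for $F,v$ with frequencies in $B_{2K_0}$,
$$
\|M(D)F\|_\infty+\|\nabla F\|_\infty\lessapprox\|F\|_\infty,\qquad \|[M(D),v\cdot\nabla]\|_{L^2\to L^2}\lessapprox\|v\|_\infty. \tag{1.3}
$$
The first bound follows by summing $O(\ell)$ dyadic blocks. The second is immediate for inputs of frequency $O(K_0)$. On a higher block of frequency $2^j$, the kernel of $M$ has first moment $O(2^{-j})$, which gives the bound $C\|\nabla v\|_\infty$. The outputs of these blocks are almost orthogonal.

### 1.6. A short survey of earlier work

(1) *Internal waves.* The kinetic equation was obtained formally in [Has66], [MO75], [Olb76] and [MB77]. Its range of validity is examined in [LPY12], and [SBS26] is a recent formal theory in two dimensions. Xiang [Xia26] proved local well-posedness of a two-dimensional kinetic equation with an angular cutoff. Extended lifespans for flows depending on two space variables are obtained in [JW24] and [DMX26].

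(2) *Semilinear equations.* For the cubic Schrödinger equation, the first derivation is [BGHS21]. The kinetic time was reached up to a small power in [DH21] and [CG19], and without loss in [DH23a] and [DH23b]. For quadratic Schrödinger models see [ACG21] and [Bru26]. For the Zakharov–Kuznetsov equation, Staffilani and Tran [ST21] reach the kinetic time on a lattice with noise. Ma [Ma22] reaches $L^{-\delta}T_{\rm kin}$, using viscosity to absorb the loss of derivatives.

(3) *Quasilinear equations.* Deng, Ionescu and Pusateri [DIP22], [DIP25] combine energy estimates with diagrams to construct random two-dimensional gravity waves up to nearly $T_{\rm kin}^{2/3}$. Lü [Lu26] derives the first-order kinetic law for the quasilinear MMT model on the same scale. His proof compares the solution with a finite tree expansion through a normal form.

We know of no earlier derivation of a wave kinetic equation from the Euler or Boussinesq equations.

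## 2. The perturbation expansion

In this section we state the estimates on the first $n_0$ terms of the expansion and deduce Theorem 1.1 from them. The estimates are proved in Section 3.

### 2.1. The series and the potential vorticity

The formal solution with datum $\zeta U_{\rm in}$ is $\sum_{n\ge1}\zeta^nU_n$, where
$$
\partial_tU_n+i\Lambda U_n=-\sum_{i+j=n}P(u_i\cdot\nabla U_j),\qquad U_n(0)=\mathbf 1_{n=1}U_{\rm in}. \tag{2.1}
$$
Each $U_n$ is real and has frequencies in $\mathcal Z\cap B_{Rn}$. It is a homogeneous polynomial of degree $n$ in the Gaussians.

Ertel's theorem states that $(\operatorname{curl}u+fe_3)\cdot\nabla(b+Nx_3)$ is transported by the flow. Equivalently,
$$
\partial_tQ+u\cdot\nabla Q=0,\qquad Q=\mathfrak qU+\mathfrak r(U,U),
$$
where
$$
\mathfrak qU=N(\operatorname{curl}u)_3+f\partial_{x_3}b,\qquad \mathfrak r(U,U')=\operatorname{div}(b'\operatorname{curl}u)=\operatorname{div}(u\times\nabla b'). \tag{2.2}
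$$
The derivation is algebraic, so the identity holds for the formal series $Q=\sum\zeta^nQ_n$.

The vortical eigenspace is spanned by $m(k)=(-Nk_2,Nk_1,0,fk_3)$, and $|m(k)|=|k|\omega(k)$. The symbol of $\mathfrak q$ is $i\,m(k)\cdot{}$. Let $\mathcal S$ have the symbol $-i\,m(k)/|m(k)|^2$, which is of size $|k|^{-1}$. Then $\mathcal S\mathfrak q=\Pi_0$ and $\mathfrak q\mathcal S=1$.

Set $z_n=\Pi_0U_n$ and $Z_n=\mathcal SQ_n$. We have $z_1=Z_1=0$ and
$$
\partial_tZ_n=-\sum_{i+j=n}\mathcal S\operatorname{div}(u_i\,\mathfrak qZ_j),\qquad z_n=Z_n-\sum_{i+j=n}\mathcal S\mathfrak r(U_i,U_j). \tag{2.3}
$$

### 2.2. Estimates of the approximate solution

**Proposition 2.1.** *For $n\le n_0$ and $1\le t\le T$,*
$$
\sup_k\mathbb E|\hat U_n(t,k)|^2\lesssim\varepsilon^2(\ell^C\varepsilon^2t)^{n-1}. \tag{2.4}
$$
*Outside an event of probability $L^Ce^{-2n_0}$, for all $n\le n_0$ and $0\le t\le T$,*
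$$
\|U_n(t)\|_\infty\lessapprox\varepsilon8^{-n},\qquad\|Z_n(t)\|_\infty\lessapprox\varepsilon^28^{-n}. \tag{2.5}
$$

By (2.3) and (1.3), the estimate (2.5) implies $\|z_n\|_\infty\lessapprox\varepsilon^28^{-n}$.

The normal form will leave us with the operator
$$
\mathcal A[F]W=-i\,\Pi\big[(\Xi F)\cdot\nabla,\Lambda\big]\Pi W-\Pi\big((\Pi W)_u\cdot\nabla\Pi F\big).
$$
By (1.3), its norm on $L^2$ is $\lessapprox\|F\|_\infty$ when $F$ has frequencies in $B_{K_0}$. Write $\|\cdot\|_{(m)}$ for the $L^2$ operator norm with input and output restricted to frequencies in $B_{Rm}$.

**Proposition 2.2.** *Outside an event of probability $L^Ce^{-2n_0}$, for all $n\le n_0$, $1\le m\le n_*$ and $0\le s\le t\le T$,*
$$
\Big\|\int_s^te^{i\tau\Lambda}\mathcal A[U_n(\tau)]e^{-i\tau\Lambda}\,d\tau\Big\|_{(m)}\lessapprox\varepsilon8^{-n}\sqrt{m(t-s)}. \tag{2.6}
$$

Let $A^{(n)}_\alpha$ denote the amplitudes of $U_n$.

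**Proposition 2.3.** *For $\alpha=(k,+)$ and $1\le t\le T$, uniformly in $k$,*
$$
\mathbb E|A_\alpha^{(2)}|^2+2\operatorname{Re}\mathbb E\big(A^{(3)}_\alpha\overline{A^{(1)}_\alpha}\big)=\varepsilon^4t\,\Big(\mathcal K(\phi)(k)+O\big((t^{-1}+t/L)^c\big)\Big).
$$

We define $\mathcal G$ as the event on which (2.5) and (2.6) hold.

The following endpoint form of Young's inequality is used in both sections. For a path $F$ defined on an interval $I$, with values in a normed space, put
$$
\|F\|_I=\sup_I\|F\|+|I|^{1/2}[F],\qquad [F]=\sup_{s\ne t}\frac{\|F(t)-F(s)\|}{|t-s|^{1/2}}.
$$

**Lemma 2.4.** *Let $|I|\le L$, and let $B(t)$ be a continuous family of linear maps between Banach spaces. Assume that $\|B(t)\|\le\gamma L$ and $\|\int_s^tB\|\le\gamma|t-s|^{1/2}$ on $I$. Then for $s,t\in I$,*
$$
\Big\|\int_s^tB(\tau)F(\tau)\,d\tau\Big\|\lesssim\ell\gamma|t-s|^{1/2}\|F\|_I .
$$

*Proof.* Divide $[s,t]$ into $2^j$ equal intervals $I'$, and set $S_j=\sum_{I'}(\int_{I'}B)F(\inf I')$. Then
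$$
\|S_0\|\le\gamma|t-s|^{1/2}\sup\|F\|,\qquad \|S_{j+1}-S_j\|\le\tfrac12\gamma[F]\,|t-s|.
$$
The distance from $S_j$ to the integral is at most $\gamma L[F]\,|t-s|^{3/2}2^{-j/2}$. Take the first $j$ with $2^j\ge L^3$. ∎

### 2.3. Bounding the higher terms

**Theorem 2.5.** *On $\mathcal G$, we have $\|U_n(t)\|_2\le2^{-n_0/2}2^{-n}$ for $n_0<n\le n_*$ and $0\le t\le T$.*

*Proof.* Let $\nu=\ell^{C_2}\varepsilon^2$, where $C_2$ will be fixed in Step 3 independently of $C_0$ and $C_1$. Then $r(t)=3e^{-\nu t}$ lies in $[2,3]$ for $t\le T$. We prove by induction on $n\in(n_0,n_*]$ that
$$
\|U_n(t)\|_2\le2^{-n_0/2}\,r(t)^{-n}. \tag{2.7}
$$
Assume (2.7) for $n_0<n<m$.

We work with polynomials $F=\sum_{n=1}^m\zeta^nF_n$, where $F_n$ has frequencies in $\mathcal Z\cap B_{Rn}$. All products are taken modulo $\zeta^{m+1}$. We use the norms
$$
\|F\|_{2,r}=\sum r^n\|F_n\|_2,\qquad \|F\|_{\infty,r}=\sum r^n\|F_n\|_\infty.
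$$
Every operator bound below holds for all $r\in[2,3]$. In particular $\nabla$ has norm $O(m)$. By the choice of $C_1$, any quantity that is $\lessapprox\varepsilon m$ is small. A *source* is a function $S(t)$ whose norm at radius $r(t)$ is at most $L^C2^{-n_0}$.

**Step 1.** (The linearized equations.) Write
$$
V=\sum_{n\le n_0}\zeta^nU_n,\quad W=\sum_{n_0<n\le m}\zeta^nU_n,\quad h=\varepsilon^{-1}\sum_{n\le n_0}\zeta^nQ_n,\quad \chi=\varepsilon^{-1}\sum_{n_0<n\le m}\zeta^nQ_n.
$$
Let $v=V_u$, $w=W_u$ and $\xi=\Xi V$. The estimate (2.5), the equations and (1.3) give
$$
\|V\|_{\infty,r}+\|\xi\|_{\infty,r}+\|h\|_{\infty,r}\lessapprox\varepsilon,\qquad \|\Pi_0V\|_{\infty,r}+\|\partial_t\xi-v\|_{\infty,r}+\|\partial_th\|_{\infty,r}\lessapprox\varepsilon^2 . \tag{2.8}
$$
The same bounds hold for the gradients.

Terms quadratic in $(W,\chi)$ involve only coefficients of order less than $m$. By the induction hypothesis and the formula for $Q$, they are sources. The part of order greater than $n_0$ of a term quadratic in $(V,h)$ is a source by (2.5). Hence, up to sources,
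$$
\partial_tW+i\Lambda W+P(v\cdot\nabla W+w\cdot\nabla V)=0,\qquad \partial_t\chi+v\cdot\nabla\chi+\operatorname{div}(hw)=0,
$$
and
$$
\varepsilon\mathcal S\chi=\Pi_0W+\mathcal CW,\qquad \mathcal CW:=\mathcal S\mathfrak r(V,W)+\mathcal S\mathfrak r(W,V).
$$
The two expressions for $\mathfrak r$ in (2.2) show that $\|\mathcal C\|\lessapprox\varepsilon$.

We take as unknown the pair $\Psi=(a,\chi)$ with $a=\Pi W$, and give it the norm $\|a\|_{2,r}+\||D|^{-1}\chi\|_{2,r}$. Then
$$
W=(1+\mathcal C)^{-1}(a+\varepsilon\mathcal S\chi)+\text{source}. \tag{2.9}
$$
So, up to a source, $W-a$ is the image of $\Psi$ under an operator of norm $\lessapprox\varepsilon$.

We write $\equiv$ for equality modulo sources and modulo terms $\mathcal R(t)\Psi$, where $\mathcal R(t)$ is linear and $\|\mathcal R(t)\|\lessapprox\varepsilon^2m$. With $X'=v\cdot\nabla$, the bounds (2.8) and (2.9) give
$$
\partial_ta\equiv-i\Lambda a-\Pi X'\Pi a-\Pi(a_u\cdot\nabla\Pi V),\qquad \partial_t\chi\equiv-X'\chi-\operatorname{div}(ha_u). \tag{2.10}
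$$

**Step 2.** (Removing the transport.) Let $X=\xi\cdot\nabla$, $Y=\Pi X\Pi$ and $Y'=\Pi X'\Pi$. These operators have norm $\lessapprox\varepsilon m$. The commutator $[X,X']$ is transport by the field $\xi\cdot\nabla v-v\cdot\nabla\xi$, which is divergence-free and of size $\lessapprox\varepsilon^2$. Also
$$
[Y,Y']=\Pi[X,X']\Pi+\Pi X[\Pi,X']\Pi-\Pi X'[\Pi,X]\Pi.
$$
Therefore (1.3) and (2.8) imply
$$
\|[Y,Y']\|+\|\partial_tY-Y'\|\lessapprox\varepsilon^2m,\qquad\|[Y,\Lambda]\|\lessapprox\varepsilon .
$$
It follows that, up to operators of norm $\lessapprox\varepsilon^2m$,
$$
(\partial_te^Y)e^{-Y}=\int_0^1e^{\sigma Y}(\partial_tY)e^{-\sigma Y}d\sigma=Y',\qquad e^YY'e^{-Y}=Y',\qquad e^Y\Lambda e^{-Y}=\Lambda+[Y,\Lambda].
$$
The last term in the equation for $a$ has norm $\lessapprox\varepsilon$, so conjugation by $e^Y$ changes it by an operator of the same negligible size. Thus $\tilde a=e^Ya$ satisfies
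$$
\partial_t\tilde a\equiv-i\Lambda\tilde a+\mathcal A[V]\tilde a. \tag{2.11}
$$

In the norm used for $\chi$, transport by a divergence-free field $y$ has norm $\lesssim m\|y\|_{\infty,r}$, because $y\cdot\nabla\chi=\operatorname{div}(y\chi)$. The same computation therefore gives
$$
\partial_t(e^X\chi)\equiv-e^X\operatorname{div}(ha_u)\equiv-\operatorname{div}(ha_u).
$$
Since $\Xi(-i\Lambda a)=a_u$, the relations (2.8) and (2.10) give $\partial_t\operatorname{div}(h\,\Xi a)\equiv\operatorname{div}(ha_u)$. Hence
$$
\tilde\chi:=e^X\chi+\operatorname{div}(h\,\Xi a)\qquad\text{satisfies}\qquad\partial_t\tilde\chi\equiv0. \tag{2.12}
$$

**Step 3.** (Closing the induction.) Put $\tilde\Psi=(e^{it\Lambda}\tilde a,\tilde\chi)$. The map $\Psi\mapsto\tilde\Psi$ and its inverse have norm $O(1)$. By (2.11) and (2.12),
$$
\partial_t\tilde\Psi=B(t)\tilde\Psi+S(t),\qquad\tilde\Psi(0)=0,
$$
where $S$ is a source and $\|B(t)\|\lessapprox\varepsilon$. By (2.6),
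$$
\Big\|\int_s^tB\Big\|\lessapprox\varepsilon\sqrt{m(t-s)}+\varepsilon^2m(t-s).
$$

On an interval $I$ of length at most $(\nu m)^{-1}$, Lemma 2.4 applies with $\gamma=\ell^C\varepsilon\sqrt m$. If $C_2$ is large, every solution of $y'=By$ then satisfies $\|y\|_I\le\|y(\inf I)\|+\frac12\|y\|_I$. So the propagator of $B$ from time $s$ to time $t$ has norm at most $2e^{\nu m(t-s)}$, for every $r\in[2,3]$.

Insert Duhamel's formula into (2.9) and extract the coefficient of $\zeta^m$. We estimate the contribution of $S(s)$ at the radius $r(s)$. Since $e^{\nu m(t-s)}r(s)^{-m}=r(t)^{-m}$, we obtain
$$
\|U_m(t)\|_2\le L^C2^{-n_0}\Big(r(t)^{-m}+\int_0^te^{\nu m(t-s)}r(s)^{-m}ds\Big)\le 2L^{C+1}2^{-n_0}r(t)^{-m}.
$$
The constant $C$ does not depend on $m$, and $n_0\ge\ell^2$. This proves (2.7) for $n=m$. ∎

### 2.4. Proof of the main theorem

**Step 1.** (Existence.) Work on $\mathcal G$ and let $U^*=\sum_{n\le n_*}U_n$. By (2.5), Theorem 2.5 and Bernstein's inequality, $\|U^*\|_{W^{4,\infty}}\lessapprox\varepsilon$. The function $U^*$ solves the equation with the residual
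$$
\sum_{i,j\le n_*,\ i+j>n_*}P(u_i\cdot\nabla U_j),
$$
whose $H^3$ norm is at most $L^C2^{-n_*}$.

The system has a local smooth solution $U$, which continues as long as its $H^3$ norm is bounded. The proof for the Euler equations [MB02, Chapter 3] applies unchanged, since $i\Lambda$ is skew-adjoint and commutes with derivatives. For $D=U-U^*$, the usual energy estimate gives, uniformly in $L$,
$$
\frac d{dt}\|D\|_{H^3}\lesssim\big(\|U^*\|_{W^{4,\infty}}+\|D\|_{H^3}\big)\|D\|_{H^3}+L^C2^{-n_*},\qquad D(0)=0.
$$
We have $\ell^C\varepsilon T=\ell^{C-C_0}\varepsilon^{-1}\le n_*/\ell$. Gronwall's inequality and a continuity argument now give $\|D\|_{H^3}\le2^{-n_*/2}$ on $[0,T]$.

Together with Theorem 2.5, this shows that $U$ exists on $[0,T]$ and that
$$
\Big\|U-\sum_{n\le n_0}U_n\Big\|_{H^3}\le2^{-n_0}. \tag{2.13}
$$
Part (1) follows from (2.13), (2.5) and the bound on $z_n$.

**Step 2.** (The spectrum.) We use Gaussian hypercontractivity [Jan97, Chapter 5]: a polynomial $F$ of degree at most $n$ satisfies $\|F\|_{L^p}\le(p-1)^{n/2}\|F\|_{L^2}$ for $p\ge2$. Combined with (2.4) and (2.13), it gives
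$$
\mathbb E\big(\mathbf 1_{\mathcal G}|A_\alpha|^2\big)=\sum_{n,n'\le n_0}\mathbb E\big(A^{(n)}_\alpha\overline{A^{(n')}_\alpha}\big)+O(e^{-c\ell^2}).
$$
The terms with $n+n'$ odd vanish. The term $n=n'=1$ equals $\varepsilon^2\phi(k)$. By (2.4), the terms with $n+n'\ge6$ have sum $\lessapprox\varepsilon^6t^2$, which is at most $\varepsilon^4t/\ell$. The terms with $n+n'=4$ are given by Proposition 2.3. Since $t/L\le\ell^{-C_0}$, part (2) follows. ∎

## 3. Diagram counting and convergence results

Section 3.1 contains a counting inequality for cubic graphs, and Section 3.2 turns it into moment bounds. Sections 3.3, 3.4 and 3.5 prove Propositions 2.1, 2.2 and 2.3.

### 3.1. Counting on cubic graphs

Consider a finite connected graph with vertex set $\mathcal V$, in which every vertex has degree three. Loops and multiple edges are allowed. A *flow* assigns a momentum in $\mathcal Z$ to each oriented edge, with a change of sign under reversal, so that momentum is conserved at every vertex. Since $0\notin\mathcal Z$, a graph with a bridge carries no flow.

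Each vertex $v$ has a nonnegative weight $\mathfrak m_v$, which is a function of its three momenta. For an edge $e$ at $v$, set
$$
M_{v,e}^2=\sup_{k_e}L^{-3}\sum\mathfrak m_v^2,
$$
where the sum runs over the momenta at $v$ that satisfy conservation and have the given $k_e$.

**Lemma 3.1.** *Let $e_0$ be an edge of a cycle $\mathscr C$. For $v\notin\mathscr C$, let $M_v$ be the largest of the three numbers $M_{v,e}$. For $v\in\mathscr C$, take the maximum over the two edges of $\mathscr C$ only. Then for every $k$,*
$$
L^{-3|\mathcal V|/2}\sum_{\text{flows with }k_{e_0}=k}\ \prod_v\mathfrak m_v\le\prod_vM_v.
$$

*Proof.* We may assume that there is no bridge. Since the degrees are three, there is then no loop and no cut vertex.

Order the vertices of $\mathscr C$ along the path $\mathscr C\setminus e_0$. If some vertices remain unordered, each component that they form is adjacent to two distinct ordered vertices. So there is a path with unordered interior joining two ordered vertices $v<v'$. Insert its interior vertices, in the order of the path, immediately after $v$. Repeat until all vertices are ordered.

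Direct every edge other than $e_0$ from its earlier to its later endpoint. Regard $e_0$ as entering the first vertex and leaving the last one. Every vertex now has an incoming and an outgoing edge. It is therefore a *split*, with one incoming edge, or a *merge*, with one outgoing edge. There are $|\mathcal V|/2$ of each kind. At a vertex of $\mathscr C$, this single edge belongs to $\mathscr C$.

Going through the vertices in order, we see that a flow is determined by $k$ and by one outgoing momentum at each split. The incoming momentum of a split depends only on the earlier choices. Summing from the last split to the first gives
$$
L^{-3|\mathcal V|/2}\sum_{\rm flows}\prod_{\rm splits}\mathfrak m_v^2\le\prod_{\rm splits}M_v^2 .
$$
Reversing the order gives the same bound for the merges. The Cauchy–Schwarz inequality finishes the proof. ∎

### 3.2. Trees and Wick's theorem

A *node* is a bilinear operator of the form
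$$
\widehat{B(F,F')}(k)=L^{-3/2}\sum_{q_1+q_2=k}\mathfrak m(q_1,q_2)\big(\hat F(q_1),\hat F'(q_2)\big).
$$
Here $\mathfrak m(q_1,q_2):\mathbb C^4\times\mathbb C^4\to\mathbb C^4$ is bilinear and vanishes unless $q_1,q_2,k\in\mathcal Z\cap B_{K_0}$. Let $|\mathfrak m|$ be the sum of the moduli of its entries. Define $\|B\|^2$ as the supremum of $L^{-3}\sum|\mathfrak m|^2$, where any one of $q_1,q_2,k$ is held fixed at any value. In particular $\|B\|\lessapprox\sup|\mathfrak m|$.

We also use *open nodes*. For these, $q_2$ and $k$ range over $\mathcal Z\cap B_{Rm}$ with $m\le n_*$, while $q_1$ stays in $B_{K_0}$. Their norm $\|B\|_\circ$ is defined in the same way, except that only $q_2$ or $k$ may be held fixed.

The *tree* of degree one is $G=U_{\rm in}/\varepsilon$, and its weight is $1$. If $F,F'$ are trees and $B$ is a node, then $B(F,F')$ is a tree. Its degree is the sum of the two degrees, and its weight is $\|B\|$ times the product of the two weights.

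Let $\mathcal P_n$ be the finite-dimensional span of the trees of degree $n$. Set
$$
\|F\|_{\mathcal P}=\inf\Big\{\sum|c_j|\,\text{weight}(F_j):\ F=\sum c_jF_j,\ F_j\text{ trees of degree }n\Big\}.
$$
Then $\|B(F,F')\|_{\mathcal P}\le\|B\|\,\|F\|_{\mathcal P}\|F'\|_{\mathcal P}$.

**Lemma 3.2.** *Let $F\in\mathcal P_n$ with $n\le n_0$, and let $B$ be an open node. Then*
$$
\mathbb E|\hat F(k)|^2\le(Cn)^n\|F\|_{\mathcal P}^2,\qquad \big(\mathbb E\|B(F,\cdot)\|_{(m)}^{2n_0}\big)^{1/2n_0}\le\ell^{Cn}\|B\|_\circ\|F\|_{\mathcal P}.
$$
*Moreover, distinct Fourier coefficients of $F$ are orthogonal in $L^2(\mathbb P)$.*

*Proof.* The matrices $\mathbb E\,\hat G(k)\otimes\hat G(k')$ are bounded and vanish unless $k+k'=0$. Orthogonality follows from Wick's theorem and conservation of momentum. For the two bounds we may assume that $F$ is a tree. The first bound is trivial for $n=1$.

For $n\ge2$, join the roots of $F$ and of its conjugate by an edge $e_0$ of momentum $k$. Wick's theorem gives at most $(2n)^n$ pairings of the leaves. Each pairing produces a connected cubic graph, and its contribution is at most $C^n$ times the sum in Lemma 3.1. If $e_0$ lies on no cycle, it is a bridge and the contribution vanishes. This proves the first bound.

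For the second bound we use the trace method, as in [CG19]. With $\mathcal B=B(F,\cdot)$, we have $\|\mathcal B\|^{2n_0}\le\operatorname{tr}(\mathcal B\mathcal B^*)^{n_0}$. The trace is a cycle $\mathscr C$ of $2n_0$ open nodes, each attached to a copy of $F$ or of its conjugate.

There are at most $(2nn_0)^{nn_0}$ pairings, and at most $L^C$ values for the momentum of one edge of $\mathscr C$. Apply Lemma 3.1 with this cycle. It uses only $\|B\|_\circ$ at the vertices of $\mathscr C$. Taking the root of order $2n_0$ gives the claim, because $L^{C/n_0}\le2$. ∎

### 3.3. An upper bound for the tree terms

*Proof of Proposition 2.1.* Put $\Phi_n=e^{it\Lambda}\Pi U_n$, so that $e^{it\Lambda}U_n=\Phi_n+z_n$. For $2\le n\le n_0$, the equations (2.1) and (2.3) take the form
$$
\begin{aligned}
\partial_t\Phi_n&=\sum_{i+j=n}\big[B_1(\Phi_i,\Phi_j)+B(z_i,\Phi_j+z_j)+B(\Phi_i,z_j)\big],\\
\partial_tZ_n&=\sum_{i+j=n}\big[B_2(\Phi_i,Z_j)+B(z_i,Z_j)\big],\\
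z_n&=Z_n+\sum_{i+j=n}B(\Phi_i+z_i,\Phi_j+z_j).
\end{aligned}\tag{3.1}
$$
The letter $B$ stands for various time-dependent nodes. All nodes in (3.1) have norm $\lessapprox1$. The initial values vanish, except that $\|Z_2(0)\|_{\mathcal P}\lessapprox\varepsilon^2$.

The symbol of $B_1$ is a sum of eight terms $e^{-it\Omega}\mathfrak m$. In each of them $\Omega=\pm\omega(q_1)\pm\omega(q_2)\pm\omega(k)$, and $\mathfrak m=O(K_0)$ is independent of time. The symbol of $B_2$ is a sum of two terms $e^{\pm it\omega(q_1)}\mathfrak m$. The estimate (A.3) for $B_1$, and the gap $\omega\ge f$ for $B_2$, give
$$
\Big\|\int_s^tB_1\Big\|+\Big\|\int_s^tB_2\Big\|\lessapprox|t-s|^{1/2}.
$$

Fix $I=[0,t_0]$ with $1\le t_0\le T$. Using the norm of $\mathcal P_n$, define $x_1=\varepsilon$ and, for $n\geq2$,
$$
x_n=\|\Phi_n\|_I+t_0^{1/2}\Big(\|Z_n\|_I+\sup_I\|z_n\|_{\mathcal P}\Big).
$$
We apply Lemma 2.4 to the terms containing $B_1$ or $B_2$. For this we regard a node as a linear map on the projective tensor product $\mathcal P_i\otimes\mathcal P_j$, where $\|F\otimes F'\|_I\le\|F\|_I\|F'\|_I$.

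Every other term in the two differential equations contains a factor $z$, of size at most $t_0^{-1/2}x$. We integrate these terms directly, at the cost of a factor $t_0$. Each line of (3.1) then contributes to the bound
$$
x_n\le\ell^Ct_0^{1/2}\sum_{i+j=n}x_ix_j.
$$
The Catalan numbers grow at most like $4^n$, so
$$
x_n\le\varepsilon\,(4\ell^C\varepsilon t_0^{1/2})^{n-1}. \tag{3.2}
$$
Together with Lemma 3.2, this proves (2.4).

Now take $t_0=T$, so that $\varepsilon T^{1/2}=\ell^{-C_0/2}$. Lemma 3.2, (3.2) and hypercontractivity give, at each $(t,x)$,
$$
\|U_n(t,x)\|_{L^{2n_0}(\mathbb P)}\lessapprox\varepsilon8^{-n},\qquad \|Z_n(t,x)\|_{L^{2n_0}(\mathbb P)}\lessapprox\varepsilon^28^{-n}.
$$
The first derivatives in $x$ obey the same bounds. By the equations, so do the first derivatives in $t$. Apply the embedding $W^{1,2n_0}\subset L^\infty$ on cubes of unit size in space-time. There are at most $L^C$ such cubes, so the same moment bounds hold for the suprema. Chebyshev's inequality gives (2.5). ∎

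### 3.4. Norm estimate for the random matrices

*Proof of Proposition 2.2.* For nonzero $k$ and $q_2$ we have $|\Lambda(k)-\Lambda(q_2)|\lesssim|k-q_2|/|q_2|$. So the symbol of $(F,W)\mapsto\mathcal A[F]W$ is $O(|q_1|)$, where $q_1$ is the frequency of $F$.

After restriction to $B_{Rm}$, we can therefore write
$$
e^{it\Lambda}\mathcal A[U_n(t)]e^{-it\Lambda}=B(t)(\Phi_n(t),\cdot).
$$
Here $B(t)$ is an open node with $\|B(t)\|_\circ\lessapprox1$. Its symbol has the same form as that of $B_1$.

In the norm $\|\cdot\|_\circ$, the summation variable is $q_1\in B_{K_0}$ and the fixed momentum has size at most $Rm$. Hence (A.3) gives
$$
\Big\|\int_s^tB\Big\|_\circ\lessapprox\sqrt{m(t-s)}.
$$
Apply Lemma 2.4 to the maps $F\mapsto B(t)(F,\cdot)$, from $\mathcal P_n$ to the space of random operators with $2n_0$ moments. By Lemma 3.2 and (3.2), the bound (2.6) holds in $L^{2n_0}(\mathbb P)$.

Chebyshev's inequality and a union bound give (2.6) for all $n,m$ and all integers $s,t$. Intervals of length at most one are handled by $\|\mathcal A[U_n]\|\lessapprox\|U_n\|_\infty$ and (2.5). ∎

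### 3.5. Asymptotics of the main terms

For three modes with $k_1+k_2+k_3=0$, set
$$
c_{1;23}=-i\big[(u_2\cdot k_3)(E_3\cdot E_1)+(u_3\cdot k_2)(E_2\cdot E_1)\big].
$$
In this formula and in the next lemma, the subscripts label modes. Incompressibility gives $|c_{1;23}|\le2|k_1|$. The equation becomes
$$
\partial_tA_\alpha+i\lambda_\alpha A_\alpha=\tfrac12L^{-3/2}\sum_{k_\beta+k_\gamma=k_\alpha}c_{\bar\alpha;\beta\gamma}A_\beta A_\gamma. \tag{3.3}
$$
At exact resonance the following relations are classical; see [Has67] and [LR91].

**Lemma 3.3.** *Let $|k_j|\le2R$, and let $\Omega=\lambda_1+\lambda_2+\lambda_3$. If all three modes are waves, then $c_{1;23}=-i\lambda_1\Gamma_{123}+O(|\Omega|)$. If mode $1$ is vortical and the other two are waves, then $c_{1;23}=O(|\Omega|)$.*

*Proof.* For three waves, put
$$
d_j=\xi_j\cdot k_{j+1}=-\xi_j\cdot k_{j-1},\qquad P_j=p_jd_{j+1}d_{j-1}.
$$
These numbers are bounded, since $|p_j|\lesssim|k_j|^{-1}$. We have $\Gamma_{123}=-\sum P_j$ and
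$$
c_{1;23}=\lambda_3d_3\,E_1\cdot E_2-\lambda_2d_2\,E_3\cdot E_1.
$$
Take the dot product of (1.1) for mode $1$ with $E_2$, do the same with the two modes exchanged, and add. The terms containing $J$ cancel. After multiplication by $d_3$ we get
$$
(\lambda_1+\lambda_2)\,d_3\,E_1\cdot E_2=i(\lambda_2P_1-\lambda_1P_2).
$$
The cyclic permutations of this identity also hold. So, modulo $O(|\Omega|)$,
$$
c_{1;23}=-i(\lambda_2P_1-\lambda_1P_2)+i(\lambda_1P_3-\lambda_3P_1)=i\lambda_1\sum P_j .
$$

For the second claim, (2.3) shows that the second term of the series satisfies $\partial_tz_2=-\partial_t\mathcal S\mathfrak r(U_1,U_1)$, for any datum made of waves. The symbol of $\mathcal S\mathfrak r$ is bounded, and the time derivative produces the factor $\lambda_2+\lambda_3=\Omega$. Compare with (3.3). ∎

For waves $\alpha,\beta$ and a mode $\gamma$ with $k_\gamma=k_\alpha-k_\beta$, put
$$
\kappa_{\alpha\beta\gamma}=c_{\bar\alpha;\beta\gamma}\,c_{\bar\gamma;\alpha\bar\beta},\qquad\Omega_{\alpha\beta\gamma}=\lambda_\beta+\lambda_\gamma-\lambda_\alpha .
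$$
For $|k_\alpha|,|k_\beta|\le R$, Lemma 3.3 gives
$$
\kappa_{\alpha\beta\gamma}=-\lambda_\alpha\lambda_\gamma|\Gamma_{\bar\alpha\beta\gamma}|^2+O(|\Omega_{\alpha\beta\gamma}|), \tag{3.4}
$$
where the first term is absent if $\gamma$ is vortical. If $k_\alpha$ and $k_\beta$ are parallel, then $\kappa$ and $\Gamma$ vanish.

**Lemma 3.4.** *Suppose that $k_\alpha$ and $k_\beta$ are not parallel. If the six denominators below are nonzero, then the following number is real:*
$$
\mu=\sum_{\beta'\in\{\beta,\bar\beta\}}\sum_\gamma\frac{\kappa_{\alpha\beta'\gamma}}{\Omega_{\alpha\beta'\gamma}}.
$$

*Proof.* We identify $\mu$ with the frequency shift in a self-adjoint problem. Let $\vartheta_\beta=k_\beta\cdot x-\lambda_\beta t$, and define $\vartheta_\alpha$ likewise. For $z\in\mathbb C$, the plane wave $V=(v,b_V)=zE_\beta e^{i\vartheta_\beta}+\text{c.c.}$ solves (B) exactly. Its pressure is $p_V=zp_\beta e^{i\vartheta_\beta}+\text{c.c.}$

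Put $D_t=\partial_t+v\cdot\nabla$. For a divergence-free field $\xi$, define
$$
W=(D_t\xi,-N\xi_3)-\xi\cdot\nabla V.
$$
Its velocity part $w$ is divergence-free, and $[D_t,\xi\cdot\nabla]=w\cdot\nabla$. It follows that
$$
P(D_tW+w\cdot\nabla V+JW)=(\mathcal M\xi,0),
$$
where
$$
\mathcal M\xi=P\big(D_t^2\xi+fe_3\times D_t\xi+N^2\xi_3e_3+(\nabla^2p_V)\xi\big).
$$
The operator $\mathcal M$ is symmetric on divergence-free fields, for the inner product given by the mean over space and time.

We compute modulo $z^2$ and $\bar z^2$. Write $\mathcal M=\mathcal M_0+z\mathcal M_++\bar z\mathcal M_-+|z|^2\mathcal M_2$, where $\mathcal M_-=\mathcal M_+^*$ and $\mathcal M_2$ is symmetric. On fields $\xi e^{i(k\cdot x-\lambda t)}$ with $\xi\perp k$, the operator $\mathcal M_0$ is a Hermitian $2\times2$ matrix $M(k,\lambda)$. Its determinant is $\lambda^2(\lambda^2-\omega(k)^2)$.

By hypothesis, $M$ is invertible at $(k_\alpha\pm k_\beta,\lambda_\alpha\pm\lambda_\beta)$. At $(k_\alpha,\lambda_\alpha)$ its determinant has a simple zero in $\lambda$. So its kernel there is spanned by $\xi_\alpha$, and $\langle\partial_\lambda M\,\xi_\alpha,\xi_\alpha\rangle$ is real and nonzero.

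We solve $\mathcal M\xi=0$ in the form
$$
\xi=e^{i(\vartheta_\alpha-\mu'|z|^2t)}\big(\xi_\alpha+z\xi_+e^{i\vartheta_\beta}+\bar z\xi_-e^{-i\vartheta_\beta}+|z|^2\xi_0\big).
$$
The orders $z$ and $\bar z$ determine $\xi_\pm$. With $y=\xi_\alpha e^{i\vartheta_\alpha}$, the equation at order $|z|^2$ can be solved for $\xi_0$ if and only if
$$
\mu'\langle\partial_\lambda M\,\xi_\alpha,\xi_\alpha\rangle=-\langle\mathcal M_2y,y\rangle+\sum_\pm\langle\mathcal M_0^{-1}\mathcal M_\pm y,\mathcal M_\pm y\rangle .
$$
This defines a real number $\mu'$.

The corresponding $W$ has the same form as $\xi$, with leading coefficient $E_\alpha$. It solves the linearization of (3.3) around $V$. At first order, its component along a mode $\gamma$ with $k_\gamma=k_\alpha-k_{\beta'}$ is
$$
\frac{c_{\bar\gamma;\alpha\bar\beta'}}{i\Omega_{\alpha\beta'\gamma}}
$$
times $\bar z$ if $\beta'=\beta$, and times $z$ if $\beta'=\bar\beta$. At order $|z|^2$, the equation for the mode $\alpha$ then reads $-i\mu'=\sum\kappa/(i\Omega)$. Hence $\mu=\mu'$. ∎

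*Proof of Proposition 2.3.* Both sides vanish for $|k|>2R$, so let $|k|\le2R$. Set
$$
\Delta_t(\Omega)=\frac{2(1-\cos t\Omega)}{\Omega^2},\qquad I_t(\Omega)=\int_0^t\!\!\int_0^se^{-i\Omega(s-s')}ds'ds=\frac t{i\Omega}+\frac{1-e^{-it\Omega}}{\Omega^2}.
$$
Iterate (3.3) and apply Wick's theorem. Pairings that would produce a zero momentum do not occur, and we find
$$
\mathbb E|A^{(2)}_\alpha|^2=\frac{\varepsilon^4}{2L^3}\sum_{\beta,\gamma\text{ waves}}|c_{\bar\alpha;\beta\gamma}|^2\phi_\beta\phi_\gamma\,\Delta_t(\Omega),
$$
$$
\mathbb E\big(A_\alpha^{(3)}\overline{A_\alpha^{(1)}}\big)=\frac{\varepsilon^4}{L^3}\sum_{\beta\text{ wave}}\sum_\gamma\kappa_{\alpha\beta\gamma}\,\phi_\alpha\phi_\beta\,I_t(\Omega).
$$

Put $\varrho(\Omega)=\min(t,|\Omega|^{-1})$, so that $|\Omega|\Delta_t\lesssim\varrho$. By Lemma 3.3,
$$
|c_{\bar\alpha;\beta\gamma}|^2\Delta_t=\lambda_\alpha^2|\Gamma|^2\Delta_t+O(\varrho).
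$$
By (3.4), for $\Omega\neq0$,
$$
2\operatorname{Re}(\kappa I_t)=-\lambda_\alpha\lambda_\gamma|\Gamma|^2\Delta_t+2t\operatorname{Im}(\kappa/\Omega)+O(\varrho),\qquad \operatorname{Im}(\kappa/\Omega)=O(1).
$$
For $\Omega=0$ the same formula holds without the middle term.

Since $\phi_{\bar\beta}=\phi_\beta$, we may group together the six terms belonging to $\beta$ and $\bar\beta$. If none of their phases $\Omega$ vanishes, the middle terms cancel by Lemma 3.4. Otherwise they are $O(t)=O(\varrho(0))$. In both cases they are absorbed by the errors.

The sum of the errors satisfies $L^{-3}\sum\varrho\lesssim\sqrt t$. This follows by dyadic summation, from (A.2) when $\gamma$ is a wave and from (A.4) when $\gamma$ is vortical.

Finally we symmetrize in $\beta$ and $\gamma$. The left side of the proposition equals
$$
\frac{\varepsilon^4}{2L^3}\sum_{\beta,\gamma\text{ waves}}H\,\Delta_t(\Omega)+O(\varepsilon^4\sqrt t),
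$$
where
$$
H=|\Gamma_{\bar\alpha\beta\gamma}|^2\lambda_\alpha\big(\lambda_\alpha\phi_\beta\phi_\gamma-\lambda_\beta\phi_\alpha\phi_\gamma-\lambda_\gamma\phi_\alpha\phi_\beta\big). \tag{3.5}
$$
Lemma A.2 completes the proof. ∎

## Appendix A. Lattice points near the resonant set

Fix $k\ne0$ and three signs, and let $\Omega(q)=\pm\omega(q)\pm\omega(q-k)\pm\omega(k)$. Lattice sums omit the points $q=0$ and $q=k$.

**Lemma A.1.** *For $\eta>0$, $K\ge1/L$ and $0<\tau\le L$,*
$$
\operatorname{vol}\{|q|\le K:|\Omega|\le\eta\}\lesssim\eta K^2(K+|k|), \tag{A.1}
$$
$$
L^{-3}\#\{q\in\mathcal Z\cap B_K:|\Omega|\le\eta\}\lesssim(\eta+L^{-1})K^2(1+K+|k|), \tag{A.2}
$$
$$
L^{-3}\sum_{q\in\mathcal Z\cap B_K}\min(\tau,|\Omega|^{-1})^2\lesssim\tau K^2(1+K+|k|). \tag{A.3}
$$
*Moreover, uniformly in $\sigma\in\mathbb R$,*
$$
L^{-3}\#\{q\in\mathcal Z\cap B_R:|\omega(q)-\sigma|\le\eta\}\lesssim\sqrt\eta+L^{-1}. \tag{A.4}
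$$

*Proof.* **Step 1.** (Geometry.) It suffices to prove (A.1) for $\eta\le\eta_0$, where $\eta_0$ is a small constant. Put $q'=q-k$ and write
$$
\pm\Omega=F-\sigma,\qquad F=\omega(q)+\iota\,\omega(q'),\qquad |\sigma|=\omega(k)\in[f,N].
$$
Let $\theta,\theta'\in[0,\pi/2]$ be the angles that $q,q'$ make with the vertical axis. We have
$$
\nabla\omega(q)=\frac{N^2-f^2}{\omega(q)|q|^4}\big(q_3^2\,q_h,\,-q_3|q_h|^2\big). \tag{A.5}
$$
The map from the direction of $q$ to the direction of $\nabla\omega(q)$ is an odd diffeomorphism of the sphere with its poles and equator removed.

Fix a small $\delta>0$, and consider a point with $|q|\le K$ and $|\Omega|\le\eta_0$. The angles cannot both exceed $\pi/2-\delta$, since $F$ would then be close to $0$ or $2N$. Three cases remain.

*Case 1: one angle, say $\theta$, lies in $[\delta,\pi/2-\delta]$.* Suppose that $|\nabla F|\le c_1|\nabla\omega(q)|$ with $c_1$ small. Then the direction of $q'$ is close to that of $-\iota q$. If $\iota=-1$, then $F$ is close to $0$. If $\iota=1$, the direction of $k=q-q'$ is close to that of $q$, and $F$ is close to $2\omega(k)$. Both alternatives contradict $|F-\sigma|\le\eta_0$. Hence
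$$
|\nabla F|\gtrsim(K+|k|)^{-1}.
$$

*Case 2: $\theta,\theta'<\delta$.* Here $\iota=1$ and $\omega(k)$ is close to $2f$, so $|k_h|\gtrsim|k|$. The horizontal slices of $\{\theta,\theta'\le\delta,\ |q|\le K\}$ are convex. On them the horizontal Hessian of $F$ is $\gtrsim K^{-2}$.

We also have $q_3q_3'>0$, since otherwise $k$ would be nearly vertical. The two vertical derivatives therefore have the same sign, and (A.5) gives
$$
|\partial_3F|\gtrsim\frac{|q_h|^2+|q_h'|^2}{(K+|k|)^3}\gtrsim\frac{|k|^2}{(K+|k|)^3}.
$$

*Case 3: one angle is below $\delta$ and the other is above $\pi/2-\delta$.* Here $\iota=-1$ and $\omega(k)$ is close to $N-f\in(f,N)$. So $|k_h|\sim|k_3|\sim|k|$, and $q$ lies within $C\delta|k|$ of $(0,0,k_3)$ or of $(k_h,0)$. In particular $|k|\lesssim K$.

Both of these points are critical points of $F$. At the first one the Hessian is
$$
(N^2-f^2)\operatorname{diag}\Big(\frac1{fk_3^2},\frac1{fk_3^2},\frac1{N|k_h|^2}\Big),
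$$
and at the second it is the negative of this matrix. By homogeneity, the Hessian stays definite and of size $|k|^{-2}$ on balls of radius $\delta_0|k|$ around the two points. The constant $\delta_0$ does not depend on $\delta$, and we take $\delta\ll\delta_0$.

**Step 2.** (Volume.) The sets that occur here are semialgebraic of bounded complexity. They therefore meet every line in a bounded number of intervals. In Case 1, some partial derivative of $F$ is $\gtrsim(K+|k|)^{-1}$. Integrating first in that direction gives (A.1).

For Cases 2 and 3, let $\psi$ have Hessian at least $m_0>0$ on a compact convex planar set. In polar coordinates $(\rho,\varphi)$ around its minimum point, $\partial_\rho\psi\ge m_0\rho$. Thus the set $\{|\psi-\sigma|\le\eta\}$ has area at most $4\pi\eta/m_0$. Apply this to $\pm F$ on horizontal slices and integrate over $|q_3|\le K$. This gives the bound $C\eta K^3$ and proves (A.1).

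**Step 3.** (Lattice points.) Replace the sums by integrals one coordinate at a time. On each line the error is $O(1/L)$, so the total error is $O(K^2/L)$. This proves (A.2), and dyadic summation gives (A.3).

For (A.4), note that $\omega^2=N^2-(N^2-f^2)\cos^2\theta$ and that $\cos\theta$ is uniformly distributed on the sphere. The volume in question is therefore $O(\sqrt\eta)$, and the lattice error is again $O(1/L)$. ∎

**Lemma A.2.** *Let $|k|\le2R$ and $1\le t\le L$. Fix the signs of $\beta$ and $\gamma$, and regard $H$ in* (3.5) *as a function of $q=k_\beta$. Then*
$$
L^{-3}\sum_qH\,\Delta_t(\Omega)=2\pi t\int H\,\delta(\Omega)\,dq+O\big(t\,(t^{-1}+t/L)^c\big).
$$

*Proof.* The function $H$ is supported in $|q|,|q-k|\le2R$. Its derivatives of order $j$ are $O(\min(|q|,|q-k|)^{-j})$. By Lemma 3.3 and the bound $|c_{1;23}|\le2|k_1|$, we also have $|H|\lesssim(|k|+|\Omega|)^2$.

By the coarea formula and (A.1), the measure $\delta(\Omega)dq$ gives mass $O(K^2(K+|k|))$ to the ball $B_K$. With (A.3), this shows that both sides of the lemma are $O(t)$. We may therefore assume that $r=(t^{-1}+t/L)^{c_0}$ is small, where $c_0>0$ is a small constant.

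If $|k|\le r$, both sides are $O(r^2t+1)$ and we are done. Let $|k|>r$. The regions $|q|\le2r$ and $|q-k|\le2r$ contribute $O(r^2t)$ to each side. The region $|\Omega|\ge\eta_0/2$ contributes $O(1)$. Removing these regions with smooth cutoffs, we replace $H$ by a function $\tilde H$.

On the support of $\tilde H$ we have
$$
|\nabla(\tilde H\Delta_t(\Omega))|\lesssim r^{-1}t\min(t^2,\Omega^{-2}).
$$
On a lattice cell meeting this support, $\Omega$ varies by $O(1/(rL))=O(1/t)$. By (A.3), replacing the sum by an integral costs $O(t^2/(rL))$. The integral equals
$$
\int_{-t}^t(t-|s|)\,\mathcal I(s)\,ds,\qquad \mathcal I(s)=\int e^{is\Omega}\tilde H\,dq .
$$

By Step 1 of the previous proof, $|\nabla\Omega|\gtrsim r^2$ on the support of $\tilde H$, except near at most two nondegenerate extrema. After rescaling by $|k|$, these extrema are uniformly nondegenerate. Integration by parts and stationary phase give
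$$
|\mathcal I(s)|\lesssim r^{-C}(1+|s|)^{-3/2}.
$$
The density $\sigma\mapsto\int\tilde H\,\delta(\Omega-\sigma)\,dq$ is continuous, since a nondegenerate extremum in three dimensions contributes only a square-root singularity. Fourier inversion then gives $\int\mathcal I=2\pi\int\tilde H\,\delta(\Omega)\,dq$.

The total error is
$$
O\Big(t\,\big(r^2+r^{-1}t/L+r^{-C}t^{-1/2}\big)\Big).
$$
For $c_0$ small, this has the required form. ∎

## References

[ACG21] I. Ampatzoglou, C. Collot, P. Germain, *Derivation of the kinetic wave equation for quadratic dispersive problems in the inhomogeneous setting*, arXiv:2107.11819.

[BGHS21] T. Buckmaster, P. Germain, Z. Hani, J. Shatah, *Onset of the wave turbulence description of the longtime behavior of the nonlinear Schrödinger equation*, Invent. Math. 225 (2021).

[Bru26] E. Brun, *Long time well-posedness and wave turbulence limit for a quadratic non-linear Schrödinger equation with well prepared random initial data*, arXiv:2609.28093.

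[CG19] C. Collot, P. Germain, *On the derivation of the homogeneous kinetic wave equation*, arXiv:1912.10368.

[DH21] Y. Deng, Z. Hani, *On the derivation of the wave kinetic equation for NLS*, Forum Math. Pi 9 (2021).

[DH23a] Y. Deng, Z. Hani, *Full derivation of the wave kinetic equation*, Invent. Math. 233 (2023).

[DH23b] Y. Deng, Z. Hani, *Long time justification of wave turbulence theory*, arXiv:2311.10082.

[DIP22], [DIP25] Y. Deng, A. Ionescu, F. Pusateri, *On the wave turbulence theory of 2D gravity waves, I and II*, arXiv:2211.10826 and arXiv:2504.14304.

[DMX26] A. Del Zotto, L. Melzi, H. Xiang, *Extended stability timescales for the 2D3C rotating stratified Boussinesq equations*, arXiv:2610.37013.

[DNY22] Y. Deng, A. Nahmod, H. Yue, *Random tensors, propagation of randomness, and nonlinear dispersive equations*, Invent. Math. 228 (2022).

[FR60] E. Frieman, M. Rotenberg, *On hydromagnetic stability of stationary equilibria*, Rev. Mod. Phys. 32 (1960).

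[Has66] K. Hasselmann, *Feynman diagrams and interaction rules of wave-wave scattering processes*, Rev. Geophys. 4 (1966).

[Has67] K. Hasselmann, *A criterion for nonlinear wave stability*, J. Fluid Mech. 30 (1967).

[Jan97] S. Janson, *Gaussian Hilbert Spaces*, Cambridge University Press, 1997.

[JW24] C. Jurja, K. Widmayer, *Long-time stability of a stably stratified rest state in the inviscid 2D Boussinesq equation*, arXiv:2408.15154.

[LEC67] A. Lempel, S. Even, I. Cederbaum, *An algorithm for planarity testing of graphs*, in Theory of Graphs, Gordon and Breach, 1967.

[LPY12] Y. Lvov, K. Polzin, N. Yokoyama, *Resonant and near-resonant internal wave interactions*, J. Phys. Oceanogr. 42 (2012).

[LR91] M.-P. Lelong, J. Riley, *Internal wave–vortical mode interactions in strongly stratified flows*, J. Fluid Mech. 232 (1991).

[Lu26] H. Lü, *The wave kinetic theory for quasilinear MMT equation*, arXiv:2608.22710.

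[Ma22] X. Ma, *Almost sharp wave kinetic theory of multidimensional KdV type equations with $d\ge3$*, arXiv:2204.06148.

[MB77] C. McComas, F. Bretherton, *Resonant interaction of oceanic internal waves*, J. Geophys. Res. 82 (1977).

[MB02] A. Majda, A. Bertozzi, *Vorticity and Incompressible Flow*, Cambridge University Press, 2002.

[MO75] P. Müller, D. Olbers, *On the dynamics of internal waves in the deep ocean*, J. Geophys. Res. 80 (1975).

[Nir72] L. Nirenberg, *An abstract form of the nonlinear Cauchy–Kowalewski theorem*, J. Differential Geom. 6 (1972).

[Olb76] D. Olbers, *Nonlinear energy transfer and the energy balance of the internal wave field in the deep ocean*, J. Fluid Mech. 74 (1976).

[SBS26] M. Shavit, O. Bühler, J. Shatah, *Wave turbulence of inertia–gravity waves: a theory for the oceanic spectrum*, arXiv:2601.01476.

[ST21] G. Staffilani, M.-B. Tran, *On the wave turbulence theory for a stochastic KdV type equation*, arXiv:2106.09819.

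[Xia26] H. Xiang, *Resonant geometry and well-posedness for the 2D Boussinesq wave kinetic equation*, arXiv:2608.15340.

[You36] L. C. Young, *An inequality of the Hölder type, connected with Stieltjes integration*, Acta Math. 67 (1936).
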